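\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb}

\numberwithin{equation}{section}

\newcommand\A{{\mathbf A}} \newcommand\bP{{\mathbf P}}
\newcommand\F{{\mathbf F}} \newcommand\G{{\mathbf G}}
\newcommand\Z{{\mathbf Z}} \newcommand\Q{{\mathbf Q}}
\newcommand\N{{\mathbf N}} \newcommand\bC{{\mathbf C}}
\newcommand\calC{{\mathcal C}} \newcommand\calT{{\mathcal T}}
\newcommand\calO{{\mathcal O}}
\newcommand\ring{{\mathsf R}}
\newcommand{\spn}[1]{\langle #1\rangle}

\newcommand\Hilb{\operatorname{Hilb}}
\newcommand\Comm{\operatorname{Comm}}
\newcommand\Rep{\operatorname{Rep}}
\newcommand\GL{\operatorname{GL}}
\newcommand\PGL{\operatorname{PGL}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\DM{\operatorname{DM}}
\newcommand\Mot{\operatorname{\mathsf{Mot}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
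\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title[Flags, motives and points in three-space]{Flags, motives and
the universality of points in three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hilbert scheme of $n$ points in the affine plane is a union of
cells.  In high dimensions Hilbert schemes of points are known to be
pathological, and dimension three is the border case.  We determine
which motives occur there: all of them do.  For any variety $Y$ over
a prime field and all large $n$, the motive of $Y$ is obtained from
that of $\Hilb^n(\A^3)$ by Tate twists, shifts, cones and direct
summands.  The same holds for the variety of triples of commuting
$n\times n$ matrices.  In particular, every simple Hodge structure
and every irreducible Galois representation coming from a variety
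over $\Q$ occurs, up to twist, in the compactly supported cohomology
of these spaces.  The proof finds planar arrays of flags in their
torus fixed loci, and shows that such arrays suffice to carry out von
Staudt's constructions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Points in Affine Space}
Let $\Hilb^n(\A^d)$ be the scheme of ideals of colength $n$ in a
polynomial ring in $d$ variables.  The ideals supported at the origin
form a projective subscheme $\Hilb^n(\A^d)_0$, the punctual Hilbert
scheme.  If we replace cyclic modules by arbitrary modules with a
basis, we get the scheme
\begin{equation}
\Comm_d(n)=\{(A_1,\ldots,A_d) : A_iA_j=A_jA_i\}
\end{equation}
of $d$-tuples of commuting $n\times n$ matrices.

For $d=2$ these spaces are arithmetically simple.  Ellingsrud and
Str\o mme \cite{ES} decomposed the Hilbert schemes into affine cells,
and Feit and Fine \cite{FF} showed that $\#\Comm_2(n)(\F_q)$ is a
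polynomial in $q$.  Some of this simplicity persists for larger $d$.
The virtual motives of $\Hilb^n(\A^3)$ are given by a product formula
in the Lefschetz class \cite{BBS}.  For $n\leq 8$ and every $d$, the
class of $\Hilb^n(\A^d)_0$ in the Grothendieck ring is a polynomial
in the Lefschetz class \cite{GMMR}.  And as $d\to\infty$ the Hilbert
scheme acquires the $\A^1$-homotopy type of a Grassmannian
\cite{HJNTY}.

On the other side stand the results inspired by Vakil's Murphy's law
\cite{Vakil}.  Erman \cite{Erman} proved that the schemes of
homogeneous ideals in five variables have arbitrary singularities.
Jelisiejew \cite{JPath} proved the same, up to retraction, for
$\Hilb^n(\A^{16})$.  Farkas, Pandharipande and Sammartano \cite{FPS}
found irrational components for $d\geq 12$.  These constructions need
more than three variables, and the problem list \cite{JOpen} singles
out $d=3$ as the border between good and bad behavior.  Our subject
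is the motivic side of this border case.

\begin{question}\label{question}
Which motives occur in the Hilbert schemes of points of $\A^3$, and
in the varieties of commuting triples?
\end{question}

We will show that there is no restriction at all, apart from the
obvious one on the field of definition.

\subsection{The Main Theorem}
Let $k$ be $\Q$ or $\F_p$.  A \emph{variety} is a separated scheme of
finite type over $k$.  Let $\DM(k)$ be the triangulated category of
motives over $k$ with rational coefficients \cite{CD}.  A variety $X$
with structure map $a$ has a motive $h(X)=a_!\Q_X$, which represents
its cohomology with compact supports.  We call a full triangulated
subcategory of $\DM(k)$ \emph{stable} if it is closed under
isomorphisms, direct summands and all Tate twists.  Let $\spn{X}$ be
the smallest stable subcategory containing $h(X)$.

\begin{theorem}\label{th:A}
Let $Y$ be a variety.  There is an integer $n_0$ such that
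$h(Y)\in\spn{X}$ whenever $n\geq n_0$, $d\geq 3$ and $X$ is one of
\begin{equation}\label{eq:list}
\Hilb^n(\A^d)_0,\quad \Hilb^n(\A^d),\quad \Hilb^n(\bP^d),\quad
\Comm_d(n).
\end{equation}
\end{theorem}

By \cite{ES}, the bound $d\geq 3$ cannot be improved.  In terms of
cohomology the theorem takes the following form.

\begin{corollary}\label{cor:A}
Let $Y$ be a variety, let $d\geq 3$, and let $X$ be as in
\eqref{eq:list} with $n$ large in terms of $Y$.
\begin{enumerate}
\item[(a)] If $k=\Q$, every simple subquotient of the mixed Hodge
structure $H^*_c(Y(\bC),\Q)$ is a Tate twist of a subquotient of
$H^*_c(X(\bC),\Q)$.
\item[(b)] If the prime $\ell$ is invertible in $k$, every
irreducible subquotient of the Galois representation
$H^*_c(Y_{\bar k},\Q_\ell)$ is a Tate twist of a subquotient of
$H^*_c(X_{\bar k},\Q_\ell)$.
\end{enumerate}
\end{corollary}

A variety over a number field is also a variety over $\Q$, so (a)
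covers all varieties defined over $\overline{\Q}$.  Totaro
\cite{Totaro} proved that the inclusion of the punctual Hilbert
scheme in $\Hilb^n(\bC^d)$ is a homotopy equivalence.  Hence (a) also
holds for the ordinary cohomology of $\Hilb^n(\bC^d)$.  For a
neighboring moduli problem, Chen and Hu \cite{ChenHu} have recently
found classes that are not of Tate type in the cohomology of Chow
varieties of space curves.

\subsection{A Reformulation in Terms of Graded Modules}
The spaces in \eqref{eq:list} carry torus actions, and we reach their
motives through the fixed loci.  Two families of schemes over $\Z$
will appear there.

Give $\N^3$ the coordinatewise order.  Let
$\delta:\N^3\to\{0,\ldots,4\}$ be a function with $\delta(0)=0$ and
$\delta(\alpha)=4$ for all but finitely many $\alpha$.  We write
$Q(\delta)$ for the closed subscheme of a product of Grassmannians
whose points over a field $K$ are the families of subspaces
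$V_\alpha\subset K^4$ with
\begin{equation}\label{eq:Q}
\dim V_\alpha=\delta(\alpha),\qquad
V_\alpha\subset V_\beta\ \text{ for }\alpha\leq\beta.
\end{equation}
Such a family is a $\Z^3$-graded submodule of $K[x,y,z]^4$ of finite
colength.  This is the usual description of equivariant sheaves on a
toric variety; see \cite{Kool}.

For a finitely supported function $\eta:\Z^3\to\N$, we write
$\Rep(\eta)$ for the affine scheme of $\Z^3$-graded
$K[x,y,z]$-module structures on $M=\bigoplus_\alpha M_\alpha$, where
$M_\alpha=K^{\eta(\alpha)}$.

From now on a \emph{scheme} is separated and of finite type over
$\Z$.  An \emph{elementary bundle} is the projectivization of a
nonzero vector bundle, a torsor under a vector bundle, or a
$\G_m$-torsor.

\begin{definition}
A nonempty class $\calC$ of schemes, closed under isomorphism, is
\emph{saturated} if it has the following two properties.
\begin{enumerate}
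\item[(S1)] If $Z\subset X$ is a closed subscheme and two of $X$,
$Z$ and $X-Z$ lie in $\calC$, then so does the third.
\item[(S2)] If $Y\to X$ is an elementary bundle, then $X\in\calC$ if
and only if $Y\in\calC$.
\end{enumerate}
\end{definition}

Theorem~\ref{th:A} will be deduced from a statement in which motives
do not appear.

\begin{theorem}\label{th:B}
Let $\calC$ be a saturated class.
\begin{enumerate}
\item[(a)] If $\calC$ contains every $Q(\delta)$, it contains every
scheme.
\item[(b)] If $\calC$ contains every $\Rep(\eta)$, it contains every
scheme.
\end{enumerate}
\end{theorem}

\subsection{Overview}
Section~\ref{sec:prelim} shows that a stable subcategory of $\DM(k)$
defines a saturated class.  In Section~\ref{sec:fixed} we prove that
$\spn{X}$ contains the motive of any torus fixed locus of $X$, and we
locate $Q(\delta)$ and $\Rep(\eta)$ in the fixed loci of the spaces
\eqref{eq:list}.  This reduces Theorem~\ref{th:A} to
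Theorem~\ref{th:B}.

For Theorem~\ref{th:B}~(a) it is enough to obtain the schemes of
configurations of points and lines in $\bP^2$, since these are
universal by the work of Mn\"ev and Sturmfels \cite{Mnev, Sturmfels}.
Payne \cite{Payne} realized such schemes as moduli of toric vector
bundles, using toric varieties adapted to the configuration.  We have
only $\A^3$, and the order on $\N^3$ does not allow us to write down
arbitrary incidences.  What it does provide, as we show in
Section~\ref{sec:arrays}, is a rectangular array of flags with
conditions on neighboring entries.  (Planar systems of flags of this
kind also arise in contact geometry \cite{CZ}.)

The main step, in Section~\ref{sec:incidence}, overcomes this
planarity.  We construct a block of five columns which tests that a
point is \emph{not} on a line, however many rows lie between the two,
and which passes the contents of those rows along unchanged.
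Incidences are then obtained by taking complements.

In Section~\ref{sec:staudt} we finish with von Staudt's
constructions.  There we follow Belkale and Brosnan \cite{BB} in
prescribing only some of the incidences, so that accidental
coincidences need no attention.  Section~\ref{sec:modules} deduces
Theorem~\ref{th:B}~(b) from (a), and Section~\ref{sec:proofs}
completes the proofs.

\subsection{Counting Points}
For a scheme $X$ let $[X]$ be the function $q\mapsto\#X(\F_q)$ on
prime powers.  As in \cite{BB}, let $\ring$ be the ring obtained from
$\Z[q]$ by inverting $q^j-q$ for all $j>1$, and let $\Mot$ be the
$\ring$-module spanned by all the $[X]$.  We will see that each
$Q(\delta)$ is a multigraded Hilbert scheme of $\Z[x,y,z]$ in the
sense of \cite{HS}.  In two variables such schemes are smooth and
irreducible \cite{MS}.  In three variables we obtain the following.

\begin{corollary}\label{cor:count}
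The counting functions of the Hilbert schemes of $\Z^2$-graded ideals
of finite colength in $\Z[x,y,z]$, for varying gradings and Hilbert
functions, span $\Mot$ over $\ring$.
\end{corollary}

We do not prove the corresponding statement for $\Hilb^n(\A^3)$
itself.  Corollary~\ref{cor:A} concerns individual cohomology groups,
and their constituents might cancel in the alternating sum.  Thus the
question in \cite{GMMR}, whether the class of $\Hilb^n(\A^d)_0$ in
the Grothendieck ring is a polynomial in the Lefschetz class, is not
decided here.

\section{Preliminary Results}\label{sec:prelim}

\subsection{Saturated Classes}
By a \emph{stratification} we mean a finite partition into the
successive differences of a chain of closed subsets.  For example,
the loci on which finitely many maps of vector bundles have given
ranks form a stratification.  All vector bundles have constant rank.

\begin{lemma}\label{lem:sat}
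Let $\calC$ be a saturated class and $X$ a scheme.
\begin{enumerate}
\item[(a)] $\emptyset\in\calC$, and $X\in\calC$ if and only if
$X_{\mathrm{red}}\in\calC$.
\item[(b)] If $X$ has a stratification with strata in $\calC$, then
$X\in\calC$.
\item[(c)] Let $E$ be a vector bundle on $X$ of rank at least $r$.
Let $Y$ be the scheme of complete flags in $E$, or of $r$-tuples of
independent vectors in $E$.  Then $X\in\calC$ if and only if
$Y\in\calC$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from (S1).  In (c), the map $Y\to X$ is a
composite of elementary bundles.  This is clear for flags.  To extend
an independent tuple by one vector, we choose a line in the quotient
by its span, then a nonzero vector on that line, and then a lift of
that vector to $E$.
\end{proof}

In view of (a) we may ignore nilpotents.  To identify two schemes it
is then enough to give morphisms in both directions between the
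reduced schemes, and to check on field-valued points that they are
inverse to each other.  We will do this without further comment.

\subsection{Motives}
We use the following standard properties of $h$; see \cite{CD}.

\begin{enumerate}
\item[(M1)] For $Z$ closed in $X$ there is a distinguished triangle
$$h(X-Z)\to h(X)\to h(Z)\to h(X-Z)[1].$$
\item[(M2)] The first Chern class of a line bundle $L$ on $X$ gives a
map $c_L:h(X)\to h(X)(1)[2]$.  It is additive in $L$.  Together with
the maps given by the restrictions of $L$ to $Z$ and $X-Z$, it forms
a morphism of the triangles in (M1).
\item[(M3)] Let $\pi:Y\to X$ be an elementary bundle.  If $Y$ is a
torsor under a vector bundle of rank $r$, then
$h(Y)\cong h(X)(-r)[-2r]$.  If $Y$ is a projective bundle with fiber
$\bP^r$, the maps $c_{\calO(1)}^j\circ\pi^*$ give an isomorphism
$$\bigoplus_{j=0}^r h(X)(-j)[-2j]\cong h(Y).$$
If $Y$ is the complement of the zero section of $L$, then $h(Y)$ is a
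twist and shift of the cone of $c_L$.
\end{enumerate}

\begin{lemma}\label{lem:nilp}
Suppose that a variety $X$ has a stratification with $r$ strata, on
each of which some nonzero power of $L$ is trivial.  Then $c_L^r=0$
on $h(X)$.
\end{lemma}

\begin{proof}
Since the coefficients are rational, $c_L$ vanishes on each stratum.
Let $U$ be the last, open, stratum and $Z=X-U$.  By induction
$c_L^{r-1}$ vanishes on $h(Z)$.  So on $h(X)$ it factors through a
twist and shift of $h(U)$, and one more application of $c_L$ gives
zero.
\end{proof}

\begin{proposition}\label{pr:stable}
If $\calT\subset\DM(k)$ is stable, then the class of schemes $X$ with
$h(X_k)\in\calT$ is saturated.
\end{proposition}

\begin{proof}
The class contains $\emptyset$, and (S1) follows from (M1).  By (M3),
only one implication in (S2) needs an argument.  Suppose that the
$\G_m$-torsor of a line bundle $L$ on $X$ belongs to the class.  Then
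the cone of $c_L$ lies in $\calT$, and by the octahedral axiom so
does the cone of every power $c_L^r$.  The bundle $L$ is trivial on
the strata of some stratification, so $c_L^r=0$ for large $r$.  A
shift of $h(X_k)$ is then a direct summand of the cone.
\end{proof}

\section{Fixed Loci}\label{sec:fixed}

\subsection{Localization}
The next result is a motivic form of the localization theorem of
equivariant cohomology \cite{AB}.  Its proof uses finite
approximations to the Borel construction, as in \cite{EG}.

\begin{proposition}\label{pr:loc}
Let a split torus $T$ act linearly on a projective space over $k$,
and let $X$ be an invariant locally closed subvariety.  Then
$h(X^T)\in\spn{X}$.
\end{proposition}

\begin{proof}
Treating the factors of $T$ one at a time, we may assume $T=\G_m$.
Put $Z=X^T$ and $U=X-Z$.  Choose homogeneous coordinates that are
eigenvectors for $T$, and stratify $U$ by the set of coordinates that
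vanish.  Let $r$ be the number of nonempty strata.  On each of them
there are two nonvanishing coordinates of different weights.  Their
ratio is an invertible function of nonzero weight.

For an invariant locally closed $W\subset X$, set
$$\widetilde W=\bigl(W\times(\A^{r+1}-0)\bigr)/\G_m.$$
This is a bundle over $\bP^r$ with fiber $W$, trivial over each
standard affine chart.  Stratifying $\bP^r$ by its standard cells, we
see that $h(\widetilde X)\in\spn{X}$.

Let $c$ be the Chern class of the pullback of $\calO_{\bP^r}(1)$.  An
invertible function of weight $e$ on $W$ trivializes the pullback of
$\calO(e)$ to $\widetilde W$.  So Lemma~\ref{lem:nilp} gives $c^r=0$
on $h(\widetilde U)$.

We have $\widetilde Z=Z\times\bP^r$.  By (M3), the map
$$\sigma=c^r\circ\pi^*:h(Z)(-r)[-2r]\to h(\widetilde Z)$$
has a left inverse.  The boundary map
$\partial:h(\widetilde Z)\to h(\widetilde U)[1]$ commutes with $c$,
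so $\partial\sigma=0$.  Therefore $\sigma$ lifts to
$h(\widetilde X)$.  The lift again has a left inverse, so
$h(Z)(-r)[-2r]$ is a direct summand of $h(\widetilde X)$.
\end{proof}

This applies to the Hilbert schemes in \eqref{eq:list} with any
diagonal torus action, because Grothendieck's projective embedding of
$\Hilb^n(\bP^d)$ is equivariant.  It also applies to $\Comm_d(n)$
with any torus acting linearly on the entries of the matrices.

\subsection{Graded Ideals}

\begin{proposition}\label{pr:hilb}
For every $\delta$ and all large $n$, the scheme $Q(\delta)$ is a
Hilbert scheme of $\Z^2$-graded ideals of colength $n$ in
$\Z[x,y,z]$.  For these $n$ and all $d\geq 3$, we have
$h(Q(\delta)_k)\in\spn{X}$ for each of the three Hilbert schemes $X$
in \eqref{eq:list}.
\end{proposition}

\begin{proof}
Choose positive integers $a,b,c$, with $a$ and $b$ coprime, so that
$\delta=4$ outside $[0,a)\times[0,b)\times[0,c)$.  Grade the
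polynomial ring by
$$\deg x=(b,0),\qquad \deg y=(a,0),\qquad \deg z=(0,1).$$
Two monomials have the same degree exactly when their ratio is a
power of $x^a/y^b$.  Let $P_e$ be the module of forms of degree $e$
in $x^a$ and $y^b$.  The homogeneous components of the ring are then
$$S_{\alpha,e}=x^{\alpha_1}y^{\alpha_2}z^{\alpha_3}P_e,\qquad
\alpha\in[0,a)\times[0,b)\times\N,\quad e\in\N.$$
Multiplication by the $i$-th variable maps $S_{\alpha,e}$ to
$S_{\alpha+e_i,e}$ by the identity of $P_e$, provided that
$\alpha+e_i$ is still in the stated range.  Here $e_1,e_2,e_3$ are
the unit vectors.  Otherwise it maps $S_{\alpha,e}$ into some
$S_{\beta,e+1}$.

Fix $c'\geq c$, and consider graded submodules
$I=\bigoplus I_{\alpha,e}$ of the following shape.
\begin{enumerate}
\item For $\alpha_3<c$, the piece $I_{\alpha,e}$ is zero if $e<3$ and
is all of $S_{\alpha,e}$ if $e>3$.  For $e=3$ it is given by a
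subbundle $V_\alpha\subset P_3$ of rank $\delta(\alpha)$.
\item For $\alpha_3\geq c$, the piece $I_{\alpha,e}$ is all of
$S_{\alpha,e}$, except that it is zero in the degrees of the
monomials $z^j$ with $c\leq j<c'$.
\end{enumerate}
These requirements say exactly that $I$ has a certain Hilbert
function.  By the description of multiplication above, $I$ is an
ideal if and only if $V_\alpha\subset V_\beta$ for
$\alpha\leq\beta$.  As $P_3$ has rank $4$, the multigraded Hilbert
scheme for this Hilbert function is $Q(\delta)$.  The colength is
$$n=6abc+\sum_\alpha(4-\delta(\alpha))+(c'-c),$$
which takes all large values as $c'$ varies.

The grading defines an action of $\G_m^2$ on $\A^3$.  Extend it to an
action of $T=\G_m^{d-1}$ on $\A^d\subset\bP^d$ by scaling each
further coordinate separately, and add those coordinates to $I$.  A
$T$-invariant finite subscheme of $\A^d$ is supported at the origin.
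Hence the fixed loci of $\Hilb^n(\A^d)_0$ and $\Hilb^n(\A^d)$ have
the same points, and these form an open and closed subset of the
fixed locus of $\Hilb^n(\bP^d)$.  On this subset the Hilbert function
is locally constant.  So in all three cases $Q(\delta)_k$ is, up to
nilpotents, open and closed in $X^T$.  Now apply
Proposition~\ref{pr:loc}.
\end{proof}

\subsection{Graded Modules}

\begin{proposition}\label{pr:comm}
If $d\geq 3$ and $n\geq\sum_\alpha\eta(\alpha)$, then
$h(\Rep(\eta)_k)\in\spn{\Comm_d(n)}$.
\end{proposition}

\begin{proof}
Giving $\eta$ a nonzero value at one point far from its support does
not change $\Rep(\eta)$.  So we may assume $n=\sum\eta(\alpha)$.  For
$t\in\G_m^d$ let $\lambda(t)$ act on $M_\alpha$ by
$t_1^{\alpha_1}t_2^{\alpha_2}t_3^{\alpha_3}$, and let $t$ act on
$\Comm_d(n)$ by
$$A_i\mapsto t_i^{-1}\lambda(t)A_i\lambda(t)^{-1}.$$
A tuple is fixed exactly when $A_iM_\alpha\subset M_{\alpha+e_i}$ for
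$i\leq 3$ and $A_i=0$ for $i>3$.  Thus the fixed locus is
$\Rep(\eta)_k$, and Proposition~\ref{pr:loc} applies.
\end{proof}

\section{Arrays of Flags}\label{sec:arrays}

In this section and the next two, $\calC$ is a saturated class that
contains every $Q(\delta)$.

\subsection{Flags on a Subset of the Plane}
A complete flag in $K^4$ is a chain $F_1\subset F_2\subset F_3$ with
$\dim F_j=j$, and we put $F_4=K^4$.  For $i\in\{0,1,2,3\}$ we write
$F\sim_iF'$ if $F_j=F'_j$ for all $j\neq i$.  Thus $\sim_0$ is
equality.

Let $\Sigma\subset\N^2$ be finite, and let
$\iota:\Sigma\to\{0,1,2,3\}$ be a labeling.  The \emph{predecessors}
of $p\in\Sigma$ are those of the points $p-(1,0)$ and $p-(0,1)$ that
lie in $\Sigma$.  Let $X(\Sigma,\iota)$ be the scheme of families
$(F^p)_{p\in\Sigma}$ of complete flags such that
\begin{equation}
F^{p'}\sim_{\iota(p)}F^p\quad\text{for every predecessor $p'$ of $p$.}
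\end{equation}

\begin{lemma}\label{lem:plane}
$X(\Sigma,\iota)\cong Q(\delta)$ for some $\delta$.
\end{lemma}

\begin{proof}
Choose $N\geq 1$ with $s+t\leq N$ for all $(s,t)\in\Sigma$.  For
$p=(s,t)\in\Sigma$ put
$$b(p)=(s,t,N-s-t),\qquad w(p)=b(p)+e_3.$$
Let $\Gamma\subset\N^3$ consist of all these points.  Two elements of
$\Gamma$ differ by a unit vector exactly when they are $b(p')$ and
$w(p)$, with $p'$ equal to $p$ or to a predecessor of $p$.

Given a family $(F^p)$, let $G^p_j=F^p_j$ for $j\neq\iota(p)$, and
$G^p_j=F^p_{j+1}$ for $j=\iota(p)$, where $1\leq j\leq 3$.  Write
each $\alpha\in\N^3$ as $3\gamma+\rho$ with $\rho\in\{0,1,2\}^3$.
This cuts $\N^3$ into cubes indexed by $\gamma$.  On the cubes
indexed by $\Gamma$ set
\begin{equation}\label{eq:cubes}
V_\alpha=\begin{cases}
F^p_{1+\min\rho}&\text{if }\gamma=b(p),\\
G^p_{1+\max\rho}&\text{if }\gamma=w(p).
\end{cases}
\end{equation}
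For $\gamma\notin\Gamma$, set $V_\alpha=K^4$ if $\gamma$ lies above
an element of $\Gamma$ or has a coordinate greater than $N+1$, and
set $V_\alpha=0$ otherwise.  The dimensions
$\delta(\alpha)=\dim V_\alpha$ do not depend on the flags.  We have
$\delta(0)=0$, and $\delta=4$ outside a finite set.

The elements of $\Gamma$ have coordinate sum $N$ or $N+1$.  It
follows that the $\gamma\notin\Gamma$ to which we assigned $K^4$ form
an upward closed set, while those to which we assigned $0$ form a
downward closed set.  So the only conditions in \eqref{eq:Q} that
matter are the inclusions $V_\alpha\subset V_{\alpha+e_i}$ with both
indices in cubes of $\Gamma$.

Consider any point $(V_\alpha)$ of $Q(\delta)$.  In a cube, each
level set of $\min\rho$ has a least element, and each level set of
$\max\rho$ has a greatest element.  Nested subspaces of the same
dimension are equal.  So the inclusions inside the cubes say
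precisely that $V_\alpha$ has the form \eqref{eq:cubes}, for complete
flags $F^p$ and chains $G^p_1\subset G^p_2\subset G^p_3$ of the
prescribed dimensions.

Now let $w(p)=b(p')+e_i$.  On the face where these two cubes meet,
$\rho_i$ equals $2$ in the first and $0$ in the second.  If $u,v$ are
the other two coordinates of $\rho$, the inclusions across the face
read
$$F^{p'}_{1+\min(u,v)}\subset G^p_{1+\max(u,v)}.$$
They are equivalent to $F^{p'}_j\subset G^p_j$ for $j=1,2,3$.  For
$p'=p$, comparing dimensions shows that $G^p$ is obtained from $F^p$
by the rule above.  For a predecessor $p'$ the condition then becomes
$F^{p'}\sim_{\iota(p)}F^p$.  Thus \eqref{eq:cubes} is the required
isomorphism.
\end{proof}

\subsection{Array Schemes}

\begin{definition}
Take a finite rectangular table.  In each cell place a variable flag
in $K^4$, not necessarily complete, with members of prescribed
dimensions.  Impose any number of conditions $U\subset U'$ or
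$U\not\subset U'$, where $U$ and $U'$ are members of the flags in two
cells with a common side.  The resulting locally closed subscheme of
a product of flag schemes is an \emph{array scheme}.
\end{definition}

The conditions $U=U'$ and $U\neq U'$, for subspaces of the same
dimension, are special cases.

\begin{proposition}\label{pr:arrays}
Every array scheme lies in $\calC$.
\end{proposition}

\begin{proof}
We first allow open conditions in Lemma~\ref{lem:plane}.  Let
$\Omega\subset\Sigma$ be a set of points each having exactly one
predecessor.  Let $X(\Sigma,\iota,\Omega)$ be the open subscheme of
$X(\Sigma,\iota)$ on which the flag at each point of $\Omega$ differs
from the flag at its predecessor.  If $p\notin\Omega$ is another such
point, then
$$X(\Sigma,\iota,\Omega\cup\{p\})=
X(\Sigma,\iota,\Omega)-X(\Sigma,\iota',\Omega),$$
where $\iota'$ is obtained from $\iota$ by changing the label of $p$
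to $0$.  By (S1) and induction on $\#\Omega$, all the
$X(\Sigma,\iota,\Omega)$ lie in $\calC$.

Now consider an array scheme.  By Lemma~\ref{lem:sat}~(c) we may
assume that its flags are complete.  The conditions on two
neighboring flags depend only on their relative position, an element
of the symmetric group $S_4$.  By Lemma~\ref{lem:sat}~(b) and the
Bruhat stratification, it suffices to treat the scheme $W$ on which
all relative positions of neighbors are prescribed.

Recall the following fact (see \cite[II.13]{Jantzen}).  If
$s_{i_1}\cdots s_{i_l}$ is a reduced word for $w$, the scheme of
pairs $(F,F')$ in relative position $w$ is isomorphic to the scheme
of sequences
$$F=F^0\sim_{i_1}F^1\sim_{i_2}\cdots\sim_{i_l}F^l=F'$$
in which consecutive flags are distinct.  In $S_4$ we have $l\leq 6$.

Index the cells by the integer points of $[0,a]\times[0,b]$, and let
$\Sigma$ consist of the integer points of $[0,7a]\times[0,7b]$ having
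a coordinate divisible by $7$.  This is a grid whose nodes correspond
to the cells.  Each edge of the grid has six interior points, and
each of these has exactly one predecessor.  On each edge, label the
first $l$ interior points with a reduced word for the prescribed
relative position, and put them in $\Omega$.  Give all other points
of $\Sigma$, including the nodes, the label $0$.  Then
$W\cong X(\Sigma,\iota,\Omega)$.
\end{proof}

\section{Incidence Schemes}\label{sec:incidence}

Let $I$ and $E$ be disjoint subsets of
$\{1,\ldots,r\}\times\{1,\ldots,s\}$.  We write $N(I,E)$ for the
scheme of points $p_1,\ldots,p_r$ and lines $\ell_1,\ldots,\ell_s$ in
$\bP^2$ such that
\begin{equation}
p_i\subset\ell_j\ \text{ for }(i,j)\in I,\qquad
p_i\not\subset\ell_j\ \text{ for }(i,j)\in E.
\end{equation}
Nothing else is required.  In particular, points or lines with
different indices may coincide.  The goal of this section is to prove
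that $N(I,E)\in\calC$.  We use the words point, line and plane for
subspaces of dimension $1$, $2$ and $3$.

\subsection{Testing One Pair}
Fix $i$ with $2\leq i\leq r$.  The \emph{block} $B_i$ is the
following array, with five columns and with rows numbered from $0$ to
$r$.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{r|c|c|c|c|c|}
\cline{2-6}
t=0 & \ell\subset A & \ell\subset\Pi & \ell\subset\Pi
    & \ell\subset\Pi' & \ell\subset A'\\ \cline{2-6}
0<t<i & p_t\subset A & D\subset m_t & p''_t\subset A''
    & D'\subset m'_t & p'_t\subset A'\\ \cline{2-6}
t=i & p_i\subset A & p_i\subset m & p_i\subset m
    & p_i\subset m & p_i\subset A'\\ \cline{2-6}
t>i & p_t\subset A & p_t & p_t & p_t & p_t\subset A'\\ \cline{2-6}
\end{array}
$$
The letters $p,D$ denote points, the letters $\ell,m$ denote lines,
and the letters $A,\Pi$ denote planes.  The cells containing any one
symbol form a connected set, so we can require that the symbol has
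the same value in all of them.  We impose in addition the following
conditions, for $0<t<i$:
\begin{gather}
D\not\subset A,\qquad D'\not\subset A',\qquad \Pi\neq\Pi',
\label{eq:b1}\\
p_t,\,p''_t\subset m_t,\qquad p''_t,\,p'_t\subset m'_t,
\label{eq:b2}\\
D\subset\Pi,\qquad \ell\subset A'',\qquad D'\subset\Pi',
\label{eq:b3}\\
D\subset m,\qquad p_i\subset A'',\qquad D'\subset m.
\label{eq:b4}
\end{gather}
Conditions \eqref{eq:b1} and \eqref{eq:b2} concern horizontal
neighbors.  Condition \eqref{eq:b3} concerns vertical neighbors in
rows $0$ and $1$, and \eqref{eq:b4} concerns vertical neighbors in
rows $i-1$ and $i$.  So $B_i$ defines an array scheme.

Geometrically, the points in the rows between $\ell$ and $p_i$ are
projected from $D$ to the plane $A''$, and then from $D'$ to $A'$.
The plane $A''$ has no cell adjacent to a cell of $A$ or $A'$.  It is
nevertheless forced to equal both.

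\begin{lemma}\label{lem:block}
Over a field $K$, suppose that the first column of $B_i$ is given.
It extends to the whole block only if $p_i\not\subset\ell$.  In that
case the extensions correspond bijectively to the pairs $(D,D')$ with
\begin{equation}\label{eq:centers}
D\not\subset A,\qquad D'\subset p_i+D,\qquad D'\neq p_i,\,D.
\end{equation}
In every extension the last column is equal to the first.
\end{lemma}

\begin{proof}
Consider an extension.  Both $\ell$ and $p_i$ lie in $A$ and in $A'$.
Hence \eqref{eq:b1}, \eqref{eq:b3} and \eqref{eq:b4} give
\begin{equation}\label{eq:sums}
\Pi=\ell\oplus D,\qquad \Pi'=\ell\oplus D',\qquad
m=p_i\oplus D=p_i\oplus D'.
\end{equation}
If $p_i\subset\ell$, then $D'\subset m\subset\Pi$, and so $\Pi'=\Pi$.
This is excluded.  Therefore $p_i\not\subset\ell$.  Each of the
planes $A$, $A''$ and $A'$ contains $\ell$ and $p_i$, so
$$A=A''=A'=\ell\oplus p_i.$$
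For $0<t<i$, the line $m_t=p_t\oplus D$ meets $A$ only in $p_t$.
Thus $p''_t=p_t$.  In the same way $m'_t=p_t\oplus D'$ and
$p'_t=p_t$.  Finally, $\Pi\neq\Pi'$ implies $D\neq D'$.  So
\eqref{eq:centers} holds, the pair $(D,D')$ determines the extension,
and the last column equals the first.

Conversely, let $p_i\not\subset\ell$ and let $(D,D')$ satisfy
\eqref{eq:centers}.  The line $p_i+D$ meets $A$ only in $p_i$, so
$D'\not\subset A$.  Define the remaining entries by the formulas just
found.  All the conditions are clear except $\Pi\neq\Pi'$.  If
$\Pi=\Pi'$, this plane contains $D+D'=m$, and then
$p_i\subset\Pi\cap A=\ell$, a contradiction.
\end{proof}

\subsection{Arbitrary Incidences}

\begin{theorem}\label{th:incidence}
Every $N(I,E)$ lies in $\calC$.
\end{theorem}

\begin{proof}
Assume first that $I=\emptyset$.  Adding or deleting a point or line
that does not occur in $E$ changes the scheme by a factor $\bP^2$.
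Since $\Spec\Z$ is one of the $Q(\delta)$, this settles the case
$E=\emptyset$.  Otherwise it allows us to assume that every line
occurs in $E$ and that the point $p_1$ does not.

List the elements $(i,j)$ of $E$ so that $j$ is nondecreasing, and
place the corresponding blocks $B_i$ side by side.  Where two blocks
meet, require the neighboring flags in rows $1,\ldots,r$ to be equal.
If the two blocks have the same $j$, require also that their lines
$\ell$ are equal.  Let $W$ be the resulting array scheme.  It lies in
$\calC$ by Proposition~\ref{pr:arrays}.

Let $N'$ be the scheme of planes $A\subset K^4$ together with points
$p_i$ and lines $\ell_j$ in $A$, such that $p_i\not\subset\ell_j$ for
$(i,j)\in E$.  Let $W'\to N'$ be the scheme of choices of one pair
$(D,D')$ as in \eqref{eq:centers} for each element of $E$.  By
Lemma~\ref{lem:block}, forgetting the other entries identifies $W$
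with $W'$ up to nilpotents.  The inverse map is a morphism because
the forgotten entries are direct sums of the retained ones, as in
\eqref{eq:sums}.

The choice of $D$ is a torsor under the vector bundle of linear maps
$K^4/A\to A$.  Given $D$, the point $D'$ is the graph of an
isomorphism from $D$ to $p_i$, so its choice is a $\G_m$-torsor.  By
(S2), $N'\in\calC$.

Let $N''\to N'$ be the scheme of bases of $A$.  Then $N''$ is the
product of $N(\emptyset,E)$ with the scheme of independent triples in
$K^4$.  Two applications of Lemma~\ref{lem:sat}~(c) give
$N(\emptyset,E)\in\calC$.

The general case follows by induction on $\#I$.  Indeed, for a pair
$e$ outside $I\cup E$, the scheme $N(I\cup\{e\},E)$ is closed in
$N(I,E)$, and its complement is $N(I,E\cup\{e\})$.
\end{proof}

\section{Von Staudt's Constructions}\label{sec:staudt}

The following is the form of the Mn\"ev--Sturmfels theorem
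\cite{Mnev, Sturmfels} that we need; compare \cite{BB}.  We include
the proof, which is short because coincidences are allowed.

\begin{proposition}\label{pr:staudt}
For every affine scheme $Y$ there are $I$ and $E$ such that $N(I,E)$
and $\PGL_3\times Y$ have isomorphic reductions.
\end{proposition}

\begin{proof}
Introducing variables for intermediate results, we can define $Y$ in
an affine space with coordinates $u_1,u_2,\ldots$ by equations of the
forms
\begin{equation}\label{eq:elementary}
u_a=1,\qquad u_a+u_b=u_c,\qquad u_au_b=u_c.
\end{equation}

Start with three points and three lines, each point lying on two of
the lines and off the third, so that they form a triangle.  Add a
fourth point lying on none of the three lines.  The scheme of such
frames is $\PGL_3$.  A frame determines coordinates in which the
three lines are the two axes and the line at infinity of $\A^2$, and
the fourth point is $(1,1)$.  For each variable $u_a$, add a point on
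the horizontal axis and off the line at infinity.  We call it
$(u_a,0)$.  The scheme is now the product of $\PGL_3$ with the affine
space.

If two points are distinct in every realization, we may add a line
through them without changing the scheme.  Dually, we may add the
intersection of two lines that are distinct in every realization.  In
this way we obtain the diagonal through $(0,0)$ and $(1,1)$, and its
point at infinity.  We can then draw the horizontal line, the
vertical line and the line of slope $1$ through any finite point
already constructed.

The vertical line through $(u_b,0)$ meets the diagonal in
$(u_b,u_b)$.  Intersecting the horizontal line through this point
with suitable vertical lines, we obtain $(0,u_b)$, $(1,u_b)$ and
$(u_a,u_b)$, for all $a$ and $b$.  Each equation in
\eqref{eq:elementary} is now a single incidence:
\begin{enumerate}
\item $u_a=1$ says that $(u_a,0)$ is on the vertical line through
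$(1,1)$;
\item $u_a+u_b=u_c$ says that $(u_a,u_c)$ is on the line of slope $1$
through $(0,u_b)$;
\item $u_au_b=u_c$ says that $(u_a,u_c)$ is on the line through
$(0,0)$ and $(1,u_b)$.
\end{enumerate}
Imposing these incidences cuts out $\PGL_3\times Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:B}~(a)]
Let $Y$ be affine.  By Theorem~\ref{th:incidence} and
Proposition~\ref{pr:staudt}, $\PGL_3\times Y\in\calC$.  The scheme
$\GL_3\times Y$ is a $\G_m$-torsor over it, so it lies in $\calC$
too.  By Lemma~\ref{lem:sat}~(c), $Y\in\calC$.  Every scheme has a
stratification by affine schemes, so Lemma~\ref{lem:sat}~(b) finishes
the proof.
\end{proof}

\section{Rank Conditions on Graded Modules}\label{sec:modules}

In this section $\calC$ is a saturated class containing every
$\Rep(\eta)$.  We write $x_1,x_2,x_3$ for the three variables.  For
$J\subset\{1,2,3\}$, a \emph{$J$-stratum} is a locally closed
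subscheme of some $\Rep(\eta)$ obtained by prescribing the rank of
$$x_j:M_\alpha\to M_{\alpha+e_j}$$
for all $\alpha$ and all $j\in J$.

\begin{proposition}\label{pr:ranks}
Every $J$-stratum lies in $\calC$.
\end{proposition}

\begin{proof}
For $J=\emptyset$ this is the hypothesis.  Assume it for $J$, and let
$i\notin J$.  Slicing by the $i$-th coordinate, we view a graded
module as a sequence
$$\cdots\to M^s\xrightarrow{\ \varphi_s\ }M^{s+1}\to\cdots$$
of bigraded modules over the other two variables.  We call the $M^s$
layers.  The ranks prescribed in a $J$-stratum are ranks of maps
inside the layers.

We will use the following operation.  Let $W$ be a reduced locally
closed subscheme of $\Rep(\eta)$ on which $\varphi_s$ has constant
rank in each bidegree.  Let $\widetilde W\to W$ be the scheme of
homogeneous bases of the image of $\varphi_s$.  By
Lemma~\ref{lem:sat}~(c), $W\in\calC$ if and only if
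$\widetilde W\in\calC$.  Insert the image as a new layer between
$M^s$ and $M^{s+1}$, shifting the later layers by one.  This
identifies $\widetilde W$ with the scheme of graded modules in which
the map into the new layer is surjective, the map out of it is
injective, and composing these two maps gives a point of $W$.  We
call this \emph{factoring} $\varphi_s$.

A \emph{marked $J$-stratum} is obtained from a $J$-stratum by marking
finitely many of the $\varphi_s$, each either as injective or as
surjective, and passing to the open subscheme where the marked maps
have these properties.  For a marked map let $\mu_s$ be the dimension
of its source in the first case, and of its target in the second.
The \emph{weight} of the marking is $\sum 3^{\mu_s}$.

We claim that every marked $J$-stratum $X$ lies in $\calC$, and we
argue by induction on the weight.  Weight zero is our assumption on
$J$.  Otherwise choose a marked map $\varphi_s$, and let $X'$ be
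obtained by removing its mark.  Then $X'\in\calC$ by induction, and
$X'-X$ is the locus where $\varphi_s$ has total rank less than
$\mu_s$.  Stratify this locus by the ranks of $\varphi_s$ in all
bidegrees.  On each stratum factor $\varphi_s$, and stratify the
result by the ranks of the $x_j$, $j\in J$, in the new layer.  The
pieces are marked $J$-strata.  In their weights the term $3^{\mu_s}$
has been replaced by two terms with sum at most
$2\cdot3^{\mu_s-1}$, so they lie in $\calC$.  Hence $X'-X\in\calC$,
and the claim follows from (S1).

Finally, take a $(J\cup\{i\})$-stratum.  Factor every $\varphi_s$
whose source and target are nonzero, and stratify by the ranks of the
$x_j$, $j\in J$, in the new layers.  The pieces are again marked
$J$-strata, so the $(J\cup\{i\})$-stratum lies in $\calC$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:B}~(b)]
Given $\delta$, let $\eta=4-\delta$ on $\N^3$ and $\eta=0$ elsewhere.
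Let $W\subset\Rep(\eta)$ be the locus where
$x_j:M_\alpha\to M_{\alpha+e_j}$ is surjective for all $j$ and all
$\alpha\in\N^3$.  It is a $\{1,2,3\}$-stratum, so $W\in\calC$.  Since
$M_0=K^4$, the kernels $V_\alpha$ of the maps $M_0\to M_\alpha$
define a morphism $W\to Q(\delta)$.  This identifies $W$ with the
scheme of choices of a basis in each quotient $K^4/V_\alpha$,
$\alpha\neq 0$.  By Lemma~\ref{lem:sat}~(c), $Q(\delta)\in\calC$.
Now apply part (a).
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{th:A}]
Since $k$ is a prime field, $Y$ is the base change to $k$ of a
separated scheme of finite type over $\Z$.  Let $\calT$ be the stable
subcategory generated by all the $h(Q(\delta)_k)$.  By
Proposition~\ref{pr:stable} and Theorem~\ref{th:B}~(a), we have
$h(Y)\in\calT$.

An object of $\calT$ is built from the generators in finitely many
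steps.  So $h(Y)$ lies in the stable subcategory generated by
finitely many of the $h(Q(\delta)_k)$.  By Proposition~\ref{pr:hilb},
all of these belong to $\spn{X}$ when $X$ is one of the Hilbert
schemes in \eqref{eq:list} and $n$ exceeds a bound independent of
$d$.  Hence $h(Y)\in\spn{X}$.

For $X=\Comm_d(n)$ the argument is the same, with $\Rep(\eta)$,
Theorem~\ref{th:B}~(b) and Proposition~\ref{pr:comm} in place of
$Q(\delta)$, Theorem~\ref{th:B}~(a) and Proposition~\ref{pr:hilb}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:A}]
The proof of Theorem~\ref{th:A} used only (M1)--(M3) and the
rationality of the coefficients.  These properties also hold for
$R\Gamma_c$ with values in the derived category of mixed Hodge
structures \cite{Saito}, or of $\ell$-adic sheaves on $\Spec k$.  So
the theorem holds in both of these categories.

Let $V$ be a simple Hodge structure or an irreducible Galois
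representation.  The complexes whose cohomology has no Tate twist of
$V$ as a subquotient form a stable subcategory.  If it contains
$R\Gamma_c(X)$, it therefore contains $R\Gamma_c(Y)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
Let $\calC$ be the class of schemes $X$ for which $[X]$ is an
$\ring$-linear combination of the $[Q(\delta)]$.  It satisfies (S1)
because counting is additive.  Passing to an elementary bundle
multiplies the counting function by $1+q+\cdots+q^r$, by $q^r$ or by
$q-1$.  These are units of $\ring$, so (S2) holds as well.  By
Theorem~\ref{th:B}~(a), the $[Q(\delta)]$ span $\Mot$.  By
Proposition~\ref{pr:hilb}, each of them is the counting function of a
Hilbert scheme of the required kind.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} M.~F. Atiyah and R.~Bott, \emph{The moment map and
equivariant cohomology}, Topology \textbf{23} (1984), 1--28.

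\bibitem{BBS} K.~Behrend, J.~Bryan and B.~Szendr\H{o}i, \emph{Motivic
degree zero Donaldson--Thomas invariants}, Invent. Math.
\textbf{192} (2013), 111--160.

\bibitem{BB} P.~Belkale and P.~Brosnan, \emph{Matroids, motives, and
a conjecture of Kontsevich}, Duke Math. J. \textbf{116} (2003),
147--188.

\bibitem{CZ} R.~Casals and E.~Zaslow, \emph{Legendrian weaves:
$N$-graph calculus, flag moduli and applications}, arXiv:2007.04943.

\bibitem{ChenHu} Y.~Chen and W.~Hu, \emph{Chow groups and odd
homology of Chow varieties of space curves}, arXiv:2611.35779.

\bibitem{CD} D.-C. Cisinski and F.~D\'eglise, \emph{Triangulated
categories of mixed motives}, Springer Monographs in Mathematics,
Springer, 2019.

\bibitem{EG} D.~Edidin and W.~Graham, \emph{Localization in
equivariant intersection theory and the Bott residue formula}, Amer.
J. Math. \textbf{120} (1998), 619--636.

\bibitem{ES} G.~Ellingsrud and S.~A. Str\o mme, \emph{On the homology
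of the Hilbert scheme of points in the plane}, Invent. Math.
\textbf{87} (1987), 343--352.

\bibitem{Erman} D.~Erman, \emph{Murphy's law for Hilbert function
strata in the Hilbert scheme of points}, Math. Res. Lett.
\textbf{19} (2012), 1277--1281.

\bibitem{FPS} G.~Farkas, R.~Pandharipande and A.~Sammartano,
\emph{Irrational components of the Hilbert schemes of points},
arXiv:2405.11997.

\bibitem{FF} W.~Feit and N.~J. Fine, \emph{Pairs of commuting
matrices over a finite field}, Duke Math. J. \textbf{27} (1960),
91--94.

\bibitem{GMMR} M.~Graffeo, S.~Monavari, R.~Moschetti and A.~T.
Ricolfi, \emph{The motive of the Hilbert scheme of points in all
dimensions}, arXiv:2406.14321.

\bibitem{HS} M.~Haiman and B.~Sturmfels, \emph{Multigraded Hilbert
schemes}, J. Algebraic Geom. \textbf{13} (2004), 725--769.

\bibitem{HJNTY} M.~Hoyois, J.~Jelisiejew, D.~Nardin, B.~Totaro and
M.~Yakerson, \emph{The Hilbert scheme of infinite affine space and
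algebraic K-theory}, arXiv:2002.11439.

\bibitem{Jantzen} J.~C. Jantzen, \emph{Representations of algebraic
groups}, second edition, Amer. Math. Soc., 2003.

\bibitem{JPath} J.~Jelisiejew, \emph{Pathologies on the Hilbert
scheme of points}, Invent. Math. \textbf{220} (2020), 581--610.

\bibitem{JOpen} J.~Jelisiejew, \emph{Open problems in deformations of
Artinian algebras, Hilbert schemes and around}, arXiv:2307.08777.

\bibitem{Kool} M.~Kool, \emph{Fixed point loci of moduli spaces of
sheaves on toric varieties}, Adv. Math. \textbf{227} (2011),
1700--1755.

\bibitem{MS} D.~Maclagan and G.~G. Smith, \emph{Smooth and
irreducible multigraded Hilbert schemes}, Adv. Math. \textbf{223}
(2010), 1608--1631.

\bibitem{Mnev} N.~E. Mn\"ev, \emph{The universality theorems on the
classification problem of configuration varieties and convex
polytopes varieties}, Lecture Notes in Math. \textbf{1346}, Springer,
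1988, 527--543.

\bibitem{Payne} S.~Payne, \emph{Moduli of toric vector bundles},
Compos. Math. \textbf{144} (2008), 1199--1213.

\bibitem{Saito} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res.
Inst. Math. Sci. \textbf{26} (1990), 221--333.

\bibitem{Sturmfels} B.~Sturmfels, \emph{On the decidability of
Diophantine problems in combinatorial geometry}, Bull. Amer. Math.
Soc. \textbf{17} (1987), 121--124.

\bibitem{Totaro} B.~Totaro, \emph{Torus actions, Morse homology, and
the Hilbert scheme of points on affine space}, \'Epijournal G\'eom.
Alg\'ebrique \textbf{5} (2021), Art.~12.

\bibitem{Vakil} R.~Vakil, \emph{Murphy's law in algebraic geometry:
badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006),
569--590.

\end{thebibliography}

\end{document}
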